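\documentclass[10pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
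\newcommand{\Sc}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Irr}{\mathcal{SAF}_{\mathrm{Irr}}}
\newcommand{\ul}{\underline}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\UU}{\mathrm{U}}

\begin{document}

\title{The Lapid--Prasad conjecture for real symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent Let $G$ be the group of real points of a connected reductive group, $\theta$ be any algebraic involution of $G$, and $H=G^{\theta}$. We prove the following for every irreducible $H$-distinguished representation $\pi$, with contragredient $\tilde\pi$:

\noindent 1) $\tilde{\pi}^{\theta}$ and $\pi$ are conjugate under the real points of the adjoint group, and so lie in the same $L$-packet.

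\noindent 2) $\tilde{\pi}\simeq\pi^{\theta}$ if $G$ is adjoint, or is one of $\UU(p,q)$, $\Sp_{2n}(\R)$, $\Sp(p,q)$, $\SO^{*}(2n)$.

The first statement settles the conjecture of Lapid and Prasad over Archimedean fields.
\end{abstract}

\maketitle
\begin{small}\tableofcontents\end{small}

\section{Introduction}

Let $\theta$ be an involution of a connected reductive group $\ul G$, both defined over $\R$. The groups $G=\ul G(\R)$ and $H=G^{\theta}$ form a \emph{real symmetric pair}. As in \cite{Gla18}, we write $\Irr(G)$ for the set of irreducible Casselman--Wallach representations of $G$. Such a representation $\pi$ is \emph{$H$-distinguished} if it has a nonzero continuous $H$-invariant functional, that is, if it embeds in $C^{\infty}(G/H)$. We write $\tilde\pi$ for the contragredient, and $\pi^{\alpha}=\pi\circ\alpha$ for an automorphism $\alpha$. Our subject is the symmetry that distinction imposes on $\pi$.

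The classical answer comes from the method of Gelfand and Kazhdan \cite{GK75}. If the anti-involution $g\mapsto\theta(g)^{-1}$ fixes all bi-$H$-invariant Schwartz distributions, the method gives $\tilde\pi\simeq\pi^{\theta}$ for distinguished $\pi$. It also gives multiplicity one, so it cannot apply to all pairs: multiplicity one already fails for $\mathrm{SL}_2(\R)$ and its diagonal torus. Lapid and Prasad predicted that the symmetry nevertheless survives at the level of $L$-packets (see \cite{Pra15} and \cite[Conjecture 1.2]{Gla18}).

\begin{conjecture}\label{conj}
Let $\theta$ be an involution of a connected reductive group $\ul G$ over a local field $F$. If an irreducible representation of $\ul G(F)$ is $\ul G^{\theta}(F)$-distinguished, then its $L$-packet is stable under $\pi\mapsto\tilde\pi^{\theta}$.
\end{conjecture}

In the Archimedean case, the conjecture was proved for $(\GL_n(\C),\UU(p,q))$ in \cite{FLO12}, for $(\GL_n(\C),\GL_n(\R))$ in \cite{Kem15}, and for all Galois pairs by Glazer \cite{Gla18}, who used the Langlands classification for complex groups. The Gelfand--Kazhdan hypothesis was verified for $(\GL_{p+q},\GL_p\times\GL_q)$ by Aizenbud and Gourevitch \cite{AG09}, and recently for holomorphic involutions of connected complex groups by Li, Xiao and Yu \cite{LXY26}; see also Ge \cite{Ge26}. For recent work over other fields, see \cite{Kap25,Dag26,DS26}.

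\subsection{Main results}

Let $G_{\mathrm{ad}}$ be the group of real points of the adjoint group of $\ul G$. It acts on $G$ by automorphisms. We prove Conjecture \ref{conj} over Archimedean fields, in a sharper form and with no restriction on $G$, $\theta$ or $\pi$.

\begin{thm}\label{main}
Let $(G,H)$ be a real symmetric pair and $\pi\in\Irr(G)$ be $H$-distinguished. Then:

a) $\tilde\pi^{\theta}\simeq\pi^{g}$ for some $g\in G_{\mathrm{ad}}$.

b) In particular, Conjecture \ref{conj} holds for $F=\R$ and $F=\C$.

c) If $G\to G_{\mathrm{ad}}$ is onto, then $\tilde\pi\simeq\pi^{\theta}$.
\end{thm}

Part c) applies to adjoint groups, complex groups, $\GL_n(\R)$, $\GL_n(\mathbb H)$, and $\SO(p,q)$ with $p\neq q$. We also obtain its conclusion for the following groups.

\begin{thm}\label{classical}
Let $G$ be $\UU(p,q)$, $\Sp_{2n}(\R)$, $\Sp(p,q)$ or $\SO^{*}(2n)$, and let $\theta$ be arbitrary. Then $\tilde\pi\simeq\pi^{\theta}$ for every $H$-distinguished $\pi\in\Irr(G)$.
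\end{thm}

\begin{rem*}
We do not decide whether $g=1$ can be taken for every $G$. One cannot replace $H$ by an arbitrary open subgroup, as shown by the character $\mathrm{sgn}\otimes1$ of $\R^{\times}\times\R^{\times}$, with $\theta$ exchanging the factors.
\end{rem*}

The idea is to replace the anti-involution by an automorphism. A \emph{Chevalley automorphism} is one that inverts a maximal torus. These form a single central class $[C]$ in the outer automorphism group of $\ul G_{\C}$. Put $\iota=[C][\theta]$. Among the real automorphisms of $\ul G$ that commute with $\theta$, let $A^{+}$ consist of those of class $1$, and $A^{-}$ of those of class $\iota$. They act on the set $X$ of real points of
\[
\ul X=\{g\theta(g)^{-1}\mid g\in\ul G\}\simeq\ul G/\ul G^{\theta}.
\]

\begin{thm}\label{dist}
The set $A^{-}$ is not empty, and it fixes every $A^{+}$-invariant Schwartz distribution on $X$.
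\end{thm}

Since it concerns automorphisms, this statement does not force multiplicity one.

\subsection{Structure of the paper}

The proof has three steps. The first uses Adams' real Chevalley involution \cite{Ada14} and an enlargement of the center.

\begin{thm*}[Step 1, Proposition \ref{step1}]
Theorem \ref{dist} implies Theorem \ref{main}.
\end{thm*}

The second is the geometric counterpart of Theorem \ref{dist}. Its content is that the automorphism can be found over $\R$.

\begin{thm*}[Step 2, Theorem \ref{step2}]
Every real Cartan subspace is fixed pointwise by an element of $A^{-}$.
\end{thm*}

The descent theorem of \cite{AG09} then leaves a linear problem.

\begin{thm*}[Step 3, Theorem \ref{step3}]
The analogue of Theorem \ref{dist} holds on the normal space to each closed orbit in $X$.
\end{thm*}

Step 3 owes much to \cite{LXY26}. Gaussian test functions, their combination with classical invariant theory, and the use of normal symbols for type EIII all appear there for complex pairs. Here we extend these arguments to real forms.

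Section 2 collects the tools. Sections 3 and 4 prove Steps 1 and 2. Section 5 carries out the descent, and Section 6 proves Step 3 and the main theorems. The pair of type EIII needs separate calculations, which are in Appendix \ref{appE}.

\section{Preliminaries}

\subsection{Basic definitions}\label{basic}

Underlined letters denote algebraic groups and varieties, and plain letters their real points. The words \emph{inner} and \emph{outer} refer to $\ul G_{\C}$. Write $\g=\h\oplus\q$ for the $\pm1$ eigenspaces of $\theta$, and fix a Cartan involution $\tau$ commuting with $\theta$. For a subalgebra $\m$ stable under both, put
\[
\m_0=\m\cap\h^{\tau},\qquad \m_1=\m\cap\q^{\tau},\qquad \m_2=\m\cap\q^{-\tau},\qquad \m_3=\m\cap\h^{-\tau}.
\]
The compact form is $\fu=\g_0+\g_1+i\g_2+i\g_3$. Automorphisms of $\g$ that commute with $\tau$ are the same as automorphisms of $\fu$ that commute with $\tau$.

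The set $A=A^{+}\cup A^{-}$ is the group of real points of a reductive group $\ul A$, and $\ul A^{+}=\ul G_{\mathrm{ad}}^{\theta}$. If $\iota=1$, then $A^{-}=A^{+}$ and Theorem \ref{dist} is trivial. If $\iota\neq1$, let $\chi:A\to\{\pm1\}$ be the character with kernel $A^{+}$.

The \emph{factors} of $\g$ are the minimal nonzero $\theta$-stable ideals $\g^{(j)}$ of $[\g,\g]$, each taken with its adjoint group. An automorphism in a given outer class is determined by its restriction to $[\g,\g]$. Hence
\begin{equation}\label{product}
A^{\pm}=\prod_j A^{\pm}(\g^{(j)}).
\end{equation}
Moreover, $A$ acts trivially on the intersection of $\q$ with the center of $\g$.

A \emph{Cartan subspace} is a maximal abelian subspace $\fc\subseteq\q$ consisting of semisimple elements. It is the Lie algebra of a torus contained in $\ul X$. A \emph{descendant} is the centralizer $\z=\g^{x}$ of a semisimple $x\in X$; we write $\z=\h_{\z}\oplus\q_{\z}$. We use the following standard facts \cite{KR71,OM80,Ric82}.
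\begin{itemize}
\item Every Cartan subspace is $H^{0}$-conjugate to a $\tau$-stable one, and then the descendants containing it are $\tau$-stable. Any commuting $a\in\g_1$, $b\in\g_2$ lie in a $\tau$-stable Cartan subspace.
\item The normalizer of $\fc$ in $\ul A$ acts on it through a finite group. So an element of $\ul A$ that fixes a generic vector of $\fc$ fixes $\fc$ pointwise.
\item The closed orbits in $\ul X$ and in $\q$ are those of the semisimple elements. The normal space at a semisimple $x\in X$ is $\q_{\z}$, where $\z=\g^x$. The Cartan subspaces of $\q_{\z}$ are Cartan subspaces of $\q$, and their tori contain $x$.
\item The $\h$-invariant polynomials on $\q$ are $\ul A^{+}$-invariant. At a regular element, that is, one whose orbit has maximal dimension, their differentials span the conormal space.
\end{itemize}

\begin{defn*}
For a descendant $\z$, let $A_{\z}$ be the group of elements of $A$ that preserve $\z$ and fix all $\h_{\z}$-invariant polynomials on $\q_{\z}$. Put $A_{\z}^{\pm}=A_{\z}\cap A^{\pm}$.
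\end{defn*}

\begin{lem}\label{Az}
Let $\z=\g^{x}$ and let $\fc\subseteq\q_{\z}$ be a Cartan subspace.

a) An element of $A$ lies in $A_{\z}$ if and only if it fixes $\fc$ pointwise after multiplication by an element of the connected complex group with Lie algebra $\ad(\h_{\z})_{\C}$. In particular, $A_{\z}$ fixes $x$.

b) If $h\in H$ lies in the identity component of $\ul G^{x}$, then $\Ad(h)\in A_{\z}^{+}$.
\end{lem}

\begin{proof}
Invariant polynomials separate the closed complex orbits. Applying this to a generic vector of $\fc$ gives the necessity in a). Conversely, an automorphism that fixes $\fc$ fixes its torus, hence $x$, and invariants are determined by their restrictions to $\fc$. Part b) is the last fact above, applied to $\z$.
\end{proof}

\begin{thm}[{\cite[Theorem 1.2 and its corollary]{Ada14}}]\label{adams}
There is a real involution $C$ of $\ul G$ that inverts a fundamental Cartan subgroup. Every such $C$ sends each semisimple element of $G$ to a $G$-conjugate of its inverse, and $\pi^{C}\simeq\tilde\pi$ for all $\pi\in\Irr(G)$.
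\end{thm}

\begin{cor}\label{compact}
Let $\gamma$ be an involution of a compact Lie algebra $\m$. Let $\ft,\ft'$ be $\gamma$-stable Cartan subalgebras, with $\ft'$ containing a Cartan subalgebra of $\m^{\gamma}$.

a) Some automorphism commuting with $\gamma$ equals $-1$ on $\ft$.

b) If $C$ commutes with $\gamma$ and equals $-1$ on $\ft'$, then some element of $\exp(\ad\m^{\gamma})C$ equals $-1$ on $\ft$.
\end{cor}

\begin{proof}
We may assume that $\m$ is semisimple. Take the real form with Cartan involution $\gamma$ of the simply connected group. It is connected, and $\ft'$ gives a fundamental Cartan subgroup. Chevalley automorphisms are involutions, so Theorem \ref{adams} applies to the $C$ of b). Apply the theorem to a real element generating a Zariski dense subgroup of the torus attached to $\ft$. We get an automorphism $\Ad(g)C$ that inverts this torus. As $\ft$ is $\gamma$-stable, the compact factor in its polar decomposition inverts the torus too. This proves both parts.
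\end{proof}

Applying a) to $(\fu,\theta)$ and multiplying by $\theta$, we get an element of $\ul A^{-}(\C)$ that fixes a complex Cartan subspace. Consequently,
\begin{equation}\label{Ag}
\ul A\text{ fixes every $\h$-invariant polynomial on }\q.
\end{equation}

\subsection{Tools from the theory of distributions}

We write $\Sc^{*}(Y)$ for the Schwartz distributions on a Nash manifold $Y$. The first tool is generalized Harish-Chandra descent.

\begin{thm}[{\cite[Theorem 3.1.1 and the end of \S3.1]{AG09}}]\label{descent}
Let a reductive group $\ul M$, possibly disconnected, act on a smooth affine variety $\ul Y$, and let $\eta$ be a character of $M$. Suppose that $\Sc^{*}(N_y)^{M_y,\eta}=0$ for every $y\in Y$ with closed orbit, where $N_y$ is the normal space to the orbit. Then $\Sc^{*}(Y)^{M,\eta}=0$.
\end{thm}

A semisimple pair is \emph{nice} if the roots $\lambda$ of a Cartan subspace in $\g_{\C}$ have multiplicities satisfying $m_{\lambda}+m_{2\lambda}\leq2$.

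\begin{thm}[Sekiguchi \cite{Sek85}; see also \cite{LS99}]\label{nice}
For a nice pair, an $\h$-invariant distribution on $\q$ that is an eigenvector of the invariant constant coefficient operators and is supported off the regular semisimple set is zero.
\end{thm}

The last tool is a real version of the Gaussian criterion of \cite[\S3]{LXY26}. Let $Y$ be a Euclidean space, $\cP$ its algebra of complex valued polynomials, and $\fs\subseteq\gl(Y)$ a Lie algebra. Let $I\subseteq\cP$ be the ideal generated by the quadratic forms $\langle Zv,v\rangle$, $Z\in\fs$.

\begin{lem}\label{gauss}
Let a compact group $L'$ act on $Y$ by isometries normalizing $\fs$, and let $L$ be a closed normal subgroup. If $L'$ acts trivially on $(\cP/I)^{L}$, then every $\xi\in\Sc^{*}(Y)$ invariant under $\fs$ and $L$ is invariant under $L'$.
\end{lem}

\begin{proof}
Subtracting the $L'$-average, we may assume that this average is zero. Suppose that $\xi\neq0$. Hermite functions span a dense subspace of the Schwartz space, so $\lambda(p)=\xi(p\,e^{-|v|^{2}/2})$ is a nonzero functional on $\cP$. Let $d$ be the lowest degree in which it is nonzero. For $p$ homogeneous of degree $d-2$, invariance under $Z\in\fs$ gives
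\[
\lambda(\langle Zv,v\rangle p)=\lambda(\partial_{Zv}p)=0.
\]
Thus $\lambda$ defines a nonzero $L$-invariant functional on $(\cP/I)_d$. It is nonzero on some $L$-invariant class. That class is $L'$-invariant, so the average of $\lambda$ is not zero, a contradiction.
\end{proof}

We mostly take $Y=\q_{\z}$ or $Y=\q\cap[\z,\z]$ for a $\tau$-stable descendant $\z$, with $\fs=\ad\h_{\z}$ and the Euclidean structure defined by $\tau$. Write $v=a+b$ with $a\in\z_1$, $b\in\z_2$. Then $I$ is generated by the coordinates of $[a,b]\in\z_3$.

\section{From distributions to representations}

\begin{lem}\label{GK}
Suppose that $\alpha\in A^{-}$ fixes every element of $\Sc^{*}(X)^{H}$, and that $\pi^{\alpha\theta}\simeq\tilde\pi$ for all $\pi\in\Irr(G)$. Then $\tilde\pi\simeq\pi^{\theta}$ for every $H$-distinguished $\pi$.
\end{lem}

\begin{proof}
The space $G/H$ is open and closed in $X$, and $\alpha$ preserves the Haar measures of $G$ and $H$. Hence $\alpha$ fixes $\Sc^{*}(G)^{H\times H}\simeq\Sc^{*}(G/H)^{H}$ pointwise.

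Since $\alpha\theta$ preserves $H$, the representation $\tilde\pi$ is distinguished too. Choose nonzero invariant functionals $\ell$ on $\pi$ and $\ell'$ on $\tilde\pi$. The map $f\mapsto\pi(f)\ell'$ is a continuous $G$-equivariant surjection $\Sc(G)\to\pi$, and $\xi(f)=\ell(\pi(f)\ell')$ is bi-$H$-invariant (see \cite[\S8]{AG09}). As $\pi$ is irreducible, the kernel of this surjection consists of those $f$ all of whose left translates are killed by $\xi$. Since $\alpha$ fixes $\xi$, it preserves the kernel. Thus $\pi^{\alpha}\simeq\pi$, and $\tilde\pi\simeq\pi^{\alpha\theta}\simeq\pi^{\theta}$.
\end{proof}

\begin{prop}\label{step1}
Theorem \ref{dist}, for all pairs, implies Theorem \ref{main}.
\end{prop}

\begin{proof}
Let $\ul Z$ be the center of $\ul G$. Write its character group as a quotient of a finitely generated free module over $\mathbb Z[\mathrm{Gal}(\C/\R)\times\mathbb Z/2]$, where the second factor acts by $\theta$. This embeds $\ul Z$ in a torus $\ul Z'$ with an involution, such that
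\[
H^{1}(\R,\ul Z')=1,\qquad H^{1}(\mathbb Z/2,Z')=1.
\]
Put $\ul G'=(\ul G\times\ul Z')/\ul Z$, extend $\theta$ to it, and let $H'=(G')^{\theta}$. By the two vanishings, $G'\to G_{\mathrm{ad}}$ and $H'\to A^{+}$ are onto.

Apply Theorem \ref{dist} to $G'$, and choose $\alpha$ in its set $A^{-}$. Then $\alpha$ fixes all $H'$-invariant Schwartz distributions. Also, $\alpha\theta$ differs from the involution of Theorem \ref{adams} by an element of $G_{\mathrm{ad}}$, hence by a conjugation in $G'$. So Lemma \ref{GK} applies to $(G',H')$.

Now let $\pi$ be $H$-distinguished. Extend it to $GZ'$, a normal subgroup of finite index in $G'$, and let $\Pi$ be an irreducible summand of the induced representation. Then $\Pi|_G$ is a finite direct sum of $G_{\mathrm{ad}}$-conjugates of $\pi$, and it contains $\pi$. The group $H'/H$ is a closed subgroup of the real torus $(\ul G'/\ul G)(\R)$. It acts on $(\Pi^{*})^{H}\neq0$, and the image of $(Z')^{\theta}$, which has finite index, acts by scalars. So there is an eigenvector. Extend its character to the torus and twist $\Pi$ by the inverse. This makes $\Pi$ an $H'$-distinguished representation and does not change $\Pi|_G$.

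Therefore $\tilde\Pi^{\theta}\simeq\Pi$, and restriction to $G$ gives a) and c). The $L$-packets of $G$ are stable under $G_{\mathrm{ad}}$ and are permuted by $\pi\mapsto\tilde\pi^{\theta}$ (see \cite{Lan89,AV16}). This gives b) over $\R$, and restriction of scalars gives it over $\C$.
\end{proof}

\section{On the geometry of real Cartan subspaces}

The goal of this section is the following theorem.

\begin{thm}\label{step2}
Every Cartan subspace $\fc\subseteq\q$ is fixed pointwise by some $\alpha\in A^{-}$. If $\fc$ is $\tau$-stable, $\alpha$ can be chosen to commute with $\tau$.
\end{thm}

\subsection{The list of factors}\label{list}

Let $\g$ be a factor with $\theta\neq1$ and $\iota\neq1$. Either $\theta$ moves the simple ideals of $\g_{\C}$, or $\g$ is absolutely simple over a field $F\in\{\R,\C\}$ and $\theta$ is $F$-linear. The class $[C]$ is nontrivial exactly in types $A_n$ ($n\geq2$), $D_{2k+1}$ and $E_6$. Cartan's classification therefore leaves five types.
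\begin{itemize}
\item[(I)] $\g=\h\otimes_{\R}E$, where $E=\R\times\R$ or $\C$, and $\theta$ is the conjugation of $E$.
\item[(II)] An $F$-form of $(\fsl_{2p},\fs(\gl_p+\gl_p))$ with $p\geq2$, or of $(\fe_6,\fsl_6+\fsl_2)$.
\item[(III)] An $F$-form of $(\fsl_{p+q},\fs(\gl_p+\gl_q))$ with $p\neq q$, or of $(\so_{2n},\gl_n)$ with $n$ odd; or the pair $(\so^{*}(p+q),\so^{*}(p)+\so^{*}(q))$ with $p-q\equiv2\pmod4$.
\item[(IV)] $(\so(V\oplus W),\so(V)+\so(W))$, where $V,W$ are quadratic spaces over $F$, and $\dim V-\dim W$ is positive and congruent to $2$ modulo $4$.
\item[(V)] An $F$-form of the pair EIII, namely $(\fe_6,\so_{10}+\C)$.
\end{itemize}
Triality adds nothing. In type $D_4$ the condition $\iota\neq1$ makes $\theta$ outer, and the real structure then preserves the unique $\theta$-stable irreducible representation of dimension $8$.

\subsection{Two general constructions}

\begin{lem}\label{inner}
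Suppose that $\tau$ is inner. Let $\fc_1\subseteq\fu_1$ be an abelian subspace and $\m$ its centralizer in $\fu$. There is an automorphism $C$ commuting with $\tau$ and $\theta$ such that:

1) $C=-1$ on a Cartan subalgebra $\ft$ of $\fu$ with $\fc_1\subseteq\ft\subseteq\fu^{\tau}$.

2) $C\theta$ preserves every $\exp(\ad\m_0)$-orbit in $\m_1$ and in $\m_2$.

\noindent The same holds with $\tau\theta$ in place of $\tau$ and the indices $1,2$ exchanged.
\end{lem}

\begin{proof}
Put $\gamma=\tau\theta$. Let $\ft'$ be the centralizer in $\m$ of a Cartan subalgebra of $\m^{\gamma}$. It is a $\gamma$-stable Cartan subalgebra of $\fu$ containing $\fc_1$. By Corollary \ref{compact}a), some automorphism $C$ of $\fu$ commutes with $\gamma$ and equals $-1$ on $\ft'$. It preserves $\m$.

Choose a $\theta$-stable Cartan subalgebra $\ft$ of $\fu^{\tau}$ containing $\fc_1$. Since $\tau$ is inner, $\ft$ is a Cartan subalgebra of $\fu$ and $\tau\in\exp(\ad\ft)$. By Corollary \ref{compact}b), we can multiply $C$ by an element of $\exp(\ad\m^{\gamma})$ so that it equals $-1$ on $\ft$. Then $C\tau C^{-1}=\tau^{-1}=\tau$, and $C$ commutes with $\theta$ as well.

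For $i=1,2$, the restriction of $C$ to the algebra $\m_0+\m_i$ lies in the Chevalley class of that algebra. So for $y\in\m_i$, the elements $y$ and $C\theta(y)=-C(y)$ are conjugate under its adjoint group. Two elements of $\m_i$ with this property are conjugate under $\exp(\ad\m_0)$ \cite[Chapter VII, \S2]{Hel78}. The last assertion follows by symmetry.
\end{proof}

\begin{lem}\label{holo}
Suppose that $\g$ is complex and $\theta$ is $\C$-linear. Let $\fc_1$ be maximal abelian in $\g_1$. Then some $\alpha\in A^{-}$ commutes with $\tau$ and fixes the Cartan subspace $\fc_1+i\fc_1$ pointwise.
\end{lem}

\begin{proof}
Apply Corollary \ref{compact}a) to $(\g^{\tau},\theta)$ and a Cartan subalgebra containing $\fc_1$. Extend the result $\C$-linearly and multiply by $\theta$.
\end{proof}

\subsection{Matrix pairs}

\begin{defn*}
Let $G\subseteq\GL_N(\R)$, with $\tau(g)=(g^{t})^{-1}$, and put $L=H\cap\OO(N)$. We call $(G,H)$ a \emph{matrix pair} if $L$ is the centralizer in $\OO(N)$ of a finite set $\cE\subseteq\OO(N)$ with the following property: for $i=1,2$, each element of $\cE$ commutes with all of $\g_i$ or anticommutes with all of $\g_i$. We call $\alpha\in A^{-}$ \emph{adapted} if it commutes with $\tau$ and preserves every $L$-orbit in $\g_1$ and in $\g_2$.
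\end{defn*}

For example, let $D=\R$, $\C$ or $\mathbb H$, and let $G$ be the general linear group, or the isometry group of a standard form, on $D^{n}=\R^{N}$. Suppose that $\theta$ comes from an automorphism of the real algebra $M_n(D)$ commuting with transposition. Then it is conjugation by some $J\in\OO(N)$. We take for $\cE$ the scalar multiplications by the standard basis of $D$, the matrix of the real part of the form, and $J$.

Up to conjugating $\theta$, this covers the pairs in Theorem \ref{classical} and the classical groups attached to type (III). For $(\so_{2n},\gl_n)$, note that the centralizer of $J$ in the orthogonal group lies in the special orthogonal group.

\begin{lem}\label{adapted}
Each of these matrix pairs has an adapted automorphism $\alpha$. For the groups in Theorem \ref{classical}, one can arrange that $\alpha^2=1$ and $\pi^{\alpha\theta}\simeq\tilde\pi$ for all $\pi\in\Irr(G)$.
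\end{lem}

\begin{proof}
If $\tau$ is inner, as it is in Theorem \ref{classical}, take $\alpha=C\theta$ from Lemma \ref{inner} with $\fc_1=0$. Then $C$ inverts a compact Cartan subgroup, and Theorem \ref{adams} applies. For complex groups, use Lemma \ref{holo}. There remain $\GL_p(D)\times\GL_q(D)\subseteq\GL_{p+q}(D)$ with $D=\R,\mathbb H$, and $\GL_n(\R)\subseteq\SO(n,n)$ with $n$ odd. Here $\tau\in A^{-}$, and it is adapted because each $b\in\g_2$ is $L$-conjugate to $-b$. In the first case, use $\mathrm{diag}(1_p,-1_q)$. In the second, $\g_2$ is the adjoint representation of $L=\OO(n)$.
\end{proof}

\begin{lem}\label{traces}
Let $(G,H)$ be a matrix pair, let $x$ lie in the real torus of a $\tau$-stable Cartan subspace, and put $\z=\g^{x}$. For $Y=\q_{\z}$, the algebra $(\cP/I)^{L^{x}}$ is generated by:

1) the $L^{x}$-invariant polynomials in $a\in\z_1$ alone, and in $b\in\z_2$ alone;

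2) the bihomogeneous components of $p(a+b)$, where $p$ is $\h_{\z}$-invariant.
\end{lem}

\begin{proof}
The matrix $x$ is normal, so both $x$ and $x^{t}$ commute with $\z$. The group $L^{x}$ is the stabilizer in $\OO(N)$ of the tuple $\cE\cup\{x\}$. Every $\OO(N)$-finite function on the compact orbit of this tuple is the restriction of a polynomial. So every element of $\cP^{L^{x}}$ is a specialization of an $\OO(N)$-invariant polynomial in several matrices. By Procesi's theorem \cite{Pro76}, $\cP^{L^{x}}$ is generated by traces of words in $a,b,x$, the elements of $\cE$, and their transposes.

We have $a^{t}=-a$, $b^{t}=b$, and $ab\equiv ba$ modulo $I$. So such a trace is congruent to $\pm\tr(wa^{m}b^{n})$, where the constant matrix $w$ commutes or anticommutes with each of $\z_1$, $\z_2$. If $mn=0$, this is of the first kind. Let $m,n>0$. If $w$ anticommutes with $\z_1$, then
\[
\tr(wa^{m}b^{n})=-\tr(wa^{m-1}b^{n}a)\equiv-\tr(wa^{m}b^{n}),
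\]
so the trace lies in $I$. The same holds if $w$ anticommutes with $\z_2$. Otherwise $w$ commutes with $\q_{\z}$. Since $\h_{\z}$ is the sum of $[\q_{\z},\q_{\z}]$ and the centralizer of $\q_{\z}$, the polynomial $\tr(wv^{m+n})$ is $\h_{\z}$-invariant. Its component of bidegree $(m,n)$ is congruent to $\binom{m+n}{m}\tr(wa^{m}b^{n})$.
\end{proof}

\begin{prop}\label{matrix}
Let $(G,H)$ be a matrix pair and let $\alpha$ be adapted.

a) Every Cartan subspace is fixed pointwise by an element of $\Ad(H)\alpha$.

b) Let $x\in X$ be semisimple and $\z=\g^{x}$. Then some element of $\Ad(H)\alpha\cap A_{\z}$ fixes every element of $\Sc^{*}(\q_{\z})^{H^{x}}$.
\end{prop}

\begin{proof}
a) By \eqref{Ag} and Lemma \ref{traces} with $x=1$, the automorphism $\alpha$ acts trivially on $(\cP/I)^{L}$. Invariants of a compact group separate its orbits, so $\alpha$ preserves the $L$-orbit of $a+b$ whenever $[a,b]=0$. Apply this to a generic vector of a $\tau$-stable Cartan subspace.

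b) After conjugation by $H$, we may take $x$ as in Lemma \ref{traces}. For $i=1,2$, choose a $\tau$-stable Cartan subspace of $\q_{\z}$ containing a maximal abelian subspace of $\z_i$. By the proof of a), some $\alpha_i\in\Ad(L)\alpha$ fixes it pointwise. Then $\alpha_i\in A_{\z}$, and $\alpha_i$ fixes the $L^{x}$-invariant polynomials on $\z_i$. Both $\alpha_i$ fix $x$, so they differ by an element of $\Ad(L^{x})$. Thus $\alpha_1$ fixes all the generators in Lemma \ref{traces}. Now use Lemma \ref{gauss}.
\end{proof}

\subsection{Proof of Theorem \ref{step2}}

We may assume that $\fc=\fc_1\oplus\fc_2$ is $\tau$-stable. If $\alpha\in A^{-}$ fixes $\fc$, so does the compact factor in its polar decomposition. Hence only the first assertion needs proof.

By \eqref{product}, we may assume that $\g$ is a factor with $\iota\neq1$. If $\theta=1$, use Theorem \ref{adams}. In type (I), $\fc$ comes from a Cartan subalgebra of $\h$. Corollary \ref{compact}a) gives an automorphism $C$ of $\h$ equal to $-1$ on this subalgebra, and we take $(C\otimes1)\theta$. If $F=\C$, all Cartan subspaces are conjugate and Lemma \ref{holo} applies.

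Let $F=\R$. If $\tau$ is inner, the automorphism $C\theta$ of Lemma \ref{inner} fixes $\fc_1$. After multiplication by an element of $\exp(\ad\m_0)$, it also fixes a generic vector of $\fc_2$, hence all of $\fc$. The case of inner $\tau\theta$ is symmetric.

We are left with the case where $\tau$ and $\tau\theta$ are both outer. The outer automorphism group embeds in $S_3$, so $\theta$ is inner and $[\tau]=[C]=\iota$. In particular, $\g$ is an inner form of the split form. Type (III) follows from Lemma \ref{adapted} and Proposition \ref{matrix}a). In type (IV), the common kernel of $\fc$ is a nonzero nondegenerate subspace of $V$, and we take the reflection in one of its anisotropic vectors. Type (V) is Lemma \ref{Estep2}.

In type (II), there is a pinning of $\g_{\C}$ for which $\theta$ is $1$ on the Cartan subalgebra and $-1$ on the simple root vectors. Let $s_0$ be its split conjugation, $\alpha_0$ its diagram involution, and $(e,h,f)$ its principal triple. The maps $s_0,\alpha_0,\theta$ commute, the first two fix the triple, and $\alpha_0\in\ul A^{-}(\C)$. The Kostant--Rallis section $\Sigma=e+\q_{\C}^{f}$ meets each regular $\ul A^{+}(\C)$-orbit exactly once, and invariant polynomials separate its points \cite{KR71}. By \eqref{Ag}, $\alpha_0$ fixes $\Sigma$ pointwise. Conjugating the pinning, we may assume that $\Sigma$ contains a generic vector $v\in\fc$.

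The conjugation defining $\g$ has the form $s=ms_0$, with $m\in\ul A^{+}(\C)$ and $m\,s_0(m)=1$. Since $s_0v=m^{-1}v$ lies in $\Sigma$, it equals $v$. So $m$ lies in the centralizer $T$ of $v$. This is a maximal torus, because $\Sigma$ consists of regular elements of $\g_{\C}$. The automorphism $\alpha_0\theta$ has class $[C]$ and sends $v$ to $-v$, so it inverts $T$. As $\theta(m)=m$, we get $\alpha_0(m)=m^{-1}$. Now $\alpha=m\alpha_0$ fixes $v$, and it is real:
\[
s\alpha s^{-1}=m\,s_0(m)\,\alpha_0\,m^{-1}=\alpha_0m^{-1}=m\alpha_0=\alpha.
\]
This completes the proof. \qed

\section{Reductions by descent}

Assume that $\iota\neq1$. For a descendant $\z$, consider the property
\begin{equation}\label{star}
\Sc^{*}(\q_{\z})^{A_{\z},\chi}=0.\tag{$\star$}
\end{equation}
By Theorem \ref{step2} and Lemma \ref{Az}, $A_{\z}^{-}$ is not empty. So \eqref{star} says that $A_{\z}^{-}$ fixes every $A_{\z}^{+}$-invariant Schwartz distribution. Put $\q'=\q\cap[\z,\z]$. Since $A_{\z}$ acts trivially on the central part of $\q_{\z}$, we may replace $\q_{\z}$ by $\q'$ in \eqref{star}.

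\begin{prop}\label{reduction}
Suppose that \eqref{star} holds for all descendants of the factors of types (I)--(V). Then Theorem \ref{dist} holds.
\end{prop}

\begin{proof}
A descendant $\z$ of $\g$ is the sum of the center of $\g$ and descendants $\z^{(j)}$ of the factors. By \eqref{product}, $A_{\z}^{\pm}=\prod_jA_{\z^{(j)}}^{\pm}$. On each factor, including those with $\iota=1$ or $\theta=1$, invariance under $A_{\z^{(j)}}^{+}$ implies invariance under $A_{\z^{(j)}}^{-}$. Testing on products of Schwartz functions, one variable at a time, gives \eqref{star} for $\z$. Since $A_{\g^{x}}$ fixes $x$, Theorem \ref{descent} gives $\Sc^{*}(X)^{A,\chi}=0$.
\end{proof}

We have two ways to verify \eqref{star}. For a nilpotent $e\in\q'$, let $N_e=\q'/[\h_{\z},e]$. Call $e$ \emph{distinguished} if its centralizer in $\q'$ consists of nilpotent elements. The role of this condition is known from \cite{Sek85,AS12}.

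\begin{lem}\label{minimal}
Let $\z$ be a descendant of minimal dimension for which \eqref{star} fails. Then $\q'\neq0$, and:

a) $[\z,\z]$ has no nice $\theta$-stable ideal on which $\theta\neq1$.

b) There is a distinguished nilpotent $e\in\q'$ whose stabilizer in $A_{\z}$ has a nonzero $\chi$-eigenvector in $\Sym(N_e)_{\C}\otimes|\det N_e|$.
\end{lem}

\begin{proof}
We have $\q'\neq0$ because $A_{\z}^{-}$ is not empty. Let $\z=\g^x$ and let $y\in\q'$ be nonzero and semisimple. Then $\z^{y}$ is a smaller descendant, namely that of $x\exp(ty)$ for small $t\neq0$. By Lemma \ref{Az}a), $A_{\z^{y}}$ is contained in $A_{\z}$ and fixes $y$. The normal space in $\q_{\z}$ at $y$ is $\q_{\z^{y}}$.

Let $p$ be a homogeneous invariant polynomial on $\q'$ of positive degree. By minimality and Theorem \ref{descent}, there are no nonzero $\chi$-equivariant Schwartz distributions on $\{p\neq0\}$. So every $\xi\in\Sc^{*}(\q')^{A_{\z},\chi}$ is supported on the nilpotent cone. The same holds for its Fourier transform, which has finite order. Hence each $p(\partial)$ acts nilpotently on $\xi$. Fix such a $\xi\neq0$.

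a) Given a nice ideal, pair $\xi$ with a suitable test function in the remaining variables. Applying invariant operators then produces a nonzero invariant eigendistribution with nilpotent support. This contradicts Theorem \ref{nice}.

b) There are finitely many nilpotent orbits. Choose $e$ on an orbit of maximal dimension in the support of $\xi$. Near this orbit, $\xi$ is supported on it and has a finite transversal order $k$. View $\xi$ as a generalized function by means of Lebesgue measure. Its transversal symbol is a nonzero equivariant section of the bundle with fiber $\Sym^{k}(N_e)_{\C}\otimes|\det N_e|$. It is smooth by equivariance, and its value at $e$ is the required vector.

The Killing form identifies $N_e^{*}$ with the centralizer of $e$ in $\q'$. Applying $p(\partial)$ multiplies the symbol by $p|_{N_e^{*}}$. As $\Sym(N_e)$ is a domain, $p$ vanishes on $N_e^{*}$. So $e$ is distinguished.
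\end{proof}

\begin{lem}\label{radical}
Let $\z$ be $\tau$-stable. Suppose that $I$ contains every $\z_0$-invariant polynomial on $\q'$ that vanishes on the real zeros of $I$. Then \eqref{star} holds.
\end{lem}

\begin{proof}
Let $L'$ be the centralizer of $\tau$ in $A_{\z}$, and $L=L'\cap A^{+}$. A real zero of $I$ lies in a $\tau$-stable Cartan subspace of $\q_{\z}$. By Theorem \ref{step2}, it is fixed by an element of $L'\setminus L$. So every $(L',\chi)$-equivariant polynomial vanishes on the real zeros, and lies in $I$. Now apply Lemma \ref{gauss}.
\end{proof}

\section{Proof of the main theorems}

We need one more lemma. It is known in the theory of the theta correspondence (see \cite{SZ15} and the references there to Rallis and Przebinda), and it follows quickly from Lemma \ref{gauss}.

\begin{lem}\label{det}
Let $V$ be a quadratic space of dimension $n$ over $\R$ or $\C$, and let $r<n$. Then $\Sc^{*}(V^{r})^{\OO(V),\det}=0$.
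\end{lem}

\begin{proof}
Split the $j$-th vector into $a_j$ and $b_j$: its positive and negative parts over $\R$, and its real and imaginary parts over $\C$. For $\fs=\so(V)$, the ideal $I$ is generated by the coordinates of $\sum_ja_j\wedge b_j$. By the first fundamental theorem, the $\det$-equivariant polynomials for the maximal compact subgroup lie in the ideal generated by the determinants of $n$ of the vectors $a_j,b_j$. Since $n>r$, every element of $\Lambda^{n}\C^{2r}$ is divisible by the standard symplectic form. So these determinants lie in $I$, and Lemma \ref{gauss} applies.
\end{proof}

\begin{thm}\label{step3}
Every descendant $\z=\g^{x}$ of a factor of type (I)--(V) satisfies \eqref{star}.
\end{thm}

\begin{proof}
In types (I) and (II), the restricted root system is reduced and the multiplicities are at most $2$. All descendants are therefore nice, and Lemma \ref{minimal}a) applies. Type (V) is treated in Sections \ref{Eproper} and \ref{Eorigin}.

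In types (III) and (IV), let $\ul G$ now be the classical group. The torus of a Cartan subspace fixes a nonzero vector in the standard representation. Hence it contains no nontrivial scalar, and maps isomorphically onto its image in the adjoint group. We may thus take $x\in G$.

In type (III), $H^{x}$ lies in the identity component of $\ul G^{x}$. Indeed, for forms of $\GL_n$ the centralizer is connected. For forms of $\SO_{2n}$, an element of $H^{x}$ has determinant $1$ on the $\pm1$ eigenspaces of $x$, because it either preserves a pair of complementary isotropic subspaces in each or is quaternionic. By Lemma \ref{Az}b), $\Ad(H^{x})\subseteq A_{\z}^{+}$. Now \eqref{star} follows from Lemma \ref{adapted} and Proposition \ref{matrix}b).

In type (IV), the fixed space of $x$ is a nondegenerate sum $V_1\oplus W_1$, with $V_1\subseteq V$, $W_1\subseteq W$ and
\[
\dim V_1-\dim W_1=\dim V-\dim W>0.
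\]
The group $\OO(V_1)$ is generated by $\SO(V_1)$ and the reflection in a vector killed by a Cartan subspace of $\q_{\z}$. So it maps to $A_{\z}$ by Lemma \ref{Az}, and $\chi$ restricts to $\det$. As a representation of $\OO(V_1)$, the space $\q_{\z}$ is the sum of $V_1\otimes W_1$ and a trivial representation. Apply Lemma \ref{det}.
\end{proof}

Theorem \ref{dist} now follows from Proposition \ref{reduction}, and Theorem \ref{main} from Proposition \ref{step1}.

\begin{proof}[Proof of Theorem \ref{classical}]
Take $\alpha$ from Lemma \ref{adapted}. Let $\ul H\rtimes\mathbb Z/2$ act on $\ul X$, with the generator acting by $\alpha$, and let $\eta$ be its sign character. Proposition \ref{matrix}b) verifies the hypothesis of Theorem \ref{descent}. So $\alpha$ fixes every element of $\Sc^{*}(X)^{H}$, and Lemma \ref{GK} applies.
\end{proof}

\appendix

\section{The pair of type EIII}\label{appE}

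\subsection{Structure and real forms}

Let $\g$ be of type (V), and regard $\ul A$ as a group over $F$. Over $\C$ we have
\[
\fe_6=\q^{-}\oplus(\so_{10}\oplus\C z)\oplus\q^{+},
\]
where $\q^{\pm}$ are the half-spin representations and $\ad z=\pm1$ on them. The group $\ul A^{+}$ is connected, and $\ul A^{-}$ exchanges $\q^{+}$ and $\q^{-}$.

Choose orthogonal roots $\beta_1,\beta_2$ in $\q^{+}$. The vectors $e_{\beta_i}+e_{-\beta_i}$ span a complex Cartan subspace. Write $\q^{\pm}=\q^{\pm}(2)\oplus\q^{\pm}(1)$, where $\beta_1^{\vee}+\beta_2^{\vee}$ acts on $\q^{\pm}(j)$ by $\pm j$. The centralizer of this element contains $\so_8$, which acts on $\q^{\pm}(2)$ by the vector representation and on $\q^{\pm}(1)$ by a half-spin representation.

The restricted roots are $\pm\epsilon_1\pm\epsilon_2$, $\pm\epsilon_i$ and $\pm2\epsilon_i$, with multiplicities $6$, $8$ and $1$. The roots of $\g^{x}$ are those trivial on $x$. Discard the center and the ideals on which $\theta=1$. Then a proper descendant with $\q'\neq0$ either has a summand $(\fsl_2,\so_2)$, or is a form of one of
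\begin{equation}\label{three}
(\fsl_6,\gl_5),\qquad(\so_8,\so_7),\qquad(\so_{10},\so_8+\so_2).
\end{equation}
The first $\fsl_6$ is the centralizer of $e_{\pm\beta_2}$, so it is stable under $\ad z$. The last pair has the roots $\pm\epsilon_1\pm\epsilon_2,\pm2\epsilon_i$; we denote it by $\g^{\sharp}$. It contains the middle one. Its $(-1)$-eigenspace is $\q^{+}(2)\oplus\q^{-}(2)$, on which $z$ acts as a generator of $\so_2$.

\begin{lem}\label{forms}
Let $F=\R$, and let $\g^{\sharp}$ be attached to a real Cartan subspace. If $\tau$ is inner, then $\g^{\sharp}$ is $\so^{*}(10)$, or $\so(V\oplus W)$ with $W$ a definite plane. If $\tau$ is outer, then $\g^{\sharp}=\so(V\oplus W)$ with $W$ a hyperbolic plane, and $V$ is definite or of signature $(4,4)$.
\end{lem}

\begin{proof}
The involution $\tau$ is outer exactly when $\tau z=-z$, that is, when $z$ is real and $\so_2$ is split. In that case $\q^{+}$ and $\q^{+}(2)$ are real, so $\so(V)$ has a real half-spin representation. This forces the signature of $V$ to be divisible by $8$.
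\end{proof}

\begin{lem}\label{Estep2}
Let $F=\R$ and let $\tau$ be outer. Then every $\tau$-stable Cartan subspace $\fc=\fc_1\oplus\fc_2$ is fixed pointwise by an element of $A^{-}$.
\end{lem}

\begin{proof}
If $\fc_2=0$, take $\tau$. If $\fc_1=0$, take $\tau\theta$. Otherwise $\tau$ acts on $\fc$ as the reflection in a restricted root. The centralizer $\m$ of $\fc_1$ is then of one of the first two kinds in \eqref{three}. Put $Y=\g_2\cap[\m,\m]$, in which $\fc_2$ is maximal abelian.

For the first kind, $\dim Y=5$, since $\ad z$ exchanges $\g_1$ and $\g_2$. For the second, $\q\cap[\m,\m]$ is similar to a nondegenerate hyperplane in $V$, so $\dim Y\in\{3,4,7\}$ by Lemma \ref{forms}. A Riemannian symmetric pair of rank one and dimension at least $2$ is transitive on spheres. So some $k\in\exp(\ad\m_0)$ equals $-1$ on $\fc_2$, and $k\tau$ fixes $\fc$.
\end{proof}

\subsection{Proper descendants}\label{Eproper}

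Let $\z$ be a minimal descendant violating \eqref{star}. We may assume that it is $\tau$-stable. Take $e$ as in Lemma \ref{minimal}b), and write $N=N_e$. Each of the following is a contradiction:
\begin{itemize}
\item[(N1)] Over $\C$, the Lie algebra of the stabilizer of $e$ has no invariants in $\Sym(N)\otimes\det N$.
\item[(N2)] Some element of $A_{\z}^{-}$ fixes $e$, and acts trivially on $|\det N|$ and on the invariants of that Lie algebra in $\Sym(N)\otimes|\det N|$.
\end{itemize}
For $F=\C$, the complexification of the underlying real normal space is $N\oplus\overline N$. The invariants then form a tensor product, so it is enough to compute with $N$.

If $e$ is regular, $N^{*}$ is spanned by differentials of invariants, and the stabilizer acts trivially on $N$. In this case (N2) holds as soon as $A_{\z}^{-}$ preserves the $A_{\z}^{+}$-orbit of $e$.

Suppose that $\z\neq\g$. By Lemma \ref{minimal}a), it is in the list \eqref{three}.

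\emph{The pair $(\fsl_6,\gl_5)$.} Over $\C$, write $e=(u,u^{*})\in\C^{5}\oplus(\C^{5})^{*}$. Being distinguished, $e$ is nonzero. If $u^{*}=0$, then $N=(\C^{5})^{*}$, and an element of $\gl_5$ that kills $u$ acts on $N$ with eigenvalues $0,1,1,1,1$. This gives (N1). The case $u=0$ is symmetric. Otherwise $e$ is regular. The $F$-points of its orbit are the pairs of nonzero vectors in $F^{5}\oplus(F^{5})^{*}$ with zero pairing, or the nonzero isotropic vectors of a Hermitian space. These sets are connected, so (N2) holds.

\emph{The orthogonal pairs over $\C$.} For $(\so_8,\so_7)$, the nonzero nilpotent elements form one regular orbit, and (N2) holds. For $\g^{\sharp}$, write a vector as $a+ib$ with real $8\times2$ matrices $a,b$. Modulo $I$ we have $a^{t}b\equiv b^{t}a$ and $ab^{t}\equiv ba^{t}$. So the matrices $a^{t}a$, $a^{t}b$, $b^{t}b$ are symmetric and commute. Their entries generate the $\SO(8)$-invariants and are $\OO(8)$-invariant. The $(\OO(2),\det)$-equivariant polynomials in symmetric $2\times2$ matrices lie in the ideal generated by the entries of commutators. Hence $\OO(8)\times\OO(2)$ acts trivially on $(\cP/I)^{\SO(8)\times\SO(2)}$. Since $A_{\z}$ acts through $\OO_8(\C)\times\OO_2(\C)$, Lemma \ref{gauss} gives \eqref{star}.

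\emph{The orthogonal pairs over $\R$.} We verify the hypothesis of Lemma \ref{radical}, using the list in Lemma \ref{forms}.
\begin{itemize}
\item Let $\q'=V\otimes W$, with $W$ definite of dimension $1$ or $2$. Write a vector as a pair of matrices $v_{\pm}$, according to the positive and negative parts of $V$. Then $I$ is generated by the entries of $v_{+}v_{-}^{t}$. It defines a variety of complexes, which is reduced \cite{DS81}. Its real points are Zariski dense.
\item For $\so^{*}(10)$, both $\q'\cap\g_1$ and $\q'\cap\g_2$ are copies of $\C^{4}$, and $I$ is generated by the real and imaginary parts of $a\wedge b$. It defines the restriction of scalars of a determinantal variety. This is again reduced, with dense real points.
\item If $W$ is hyperbolic and $V$ is definite, $I$ is generated by one indefinite quadratic form of rank $16$. The same conclusion holds.
\end{itemize}
It remains to treat hyperbolic $W$ and $V$ of signature $(4,4)$. Here $v_{\pm}$ are $4\times2$ matrices, and the invariants are generated by the entries of $P=v_{+}^{t}v_{+}$ and $Q=v_{-}^{t}v_{-}$. The ideal $I$ is generated by $P_{12}+Q_{12}$ and the entries of $v_{+}v_{-}^{t}$, so $PQ\equiv0$. Put $t=P_{12}$, and let $p_i,q_i$ be the diagonal entries. Modulo $I$, the invariants form a quotient of
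\[
R=\C[p_1,p_2,q_1,q_2,t]\big/\bigl(p_1q_1-t^{2},\ p_2q_2-t^{2},\ t(p_1-q_2),\ t(p_2-q_1)\bigr).
\]
Every positive semidefinite solution $(P,Q)$ comes from a real zero of $I$. Let $f\in R$ vanish on all such solutions. The diagonal ones are dense in the reduced scheme $\operatorname{Spec}R/(t)$, so $f=tf_1$. Those with $P$ of rank one and $Q$ its adjugate are dense in the integral quadric cone $\operatorname{Spec}R/(p_1-q_2,p_2-q_1)$. So $f_1\in(p_1-q_2,p_2-q_1)$, and $f=0$, as required.

\subsection{The nilpotent cone of EIII}\label{Eorigin}

We are left with $\z=\g$. Over $\C$, write $e=e^{+}+e^{-}$ with $e^{\pm}\in\q^{\pm}$. The group $\ul A^{+}$ has three orbits on $\q^{\pm}$: zero, the highest weight orbit, and an open orbit \cite{Igu70}.

\begin{lem}
At least one of $e^{\pm}$ lies in the open orbit.
\end{lem}

\begin{proof}
Suppose not. Two parabolic subgroups contain a common maximal torus, so we may assume that $e^{+}\in\C e_{\mu}$ and $e^{-}\in\C e_{-\nu}$ for roots $\mu,\nu$ in $\q^{+}$. If a component is zero, take $\mu=\nu$. As weights of $\so_{10}$, the roots in $\q^{+}$ are $\frac12(\pm1,\dots,\pm1)$ with an even number of minus signs. Two of them are orthogonal in $E_6$ exactly when they differ in four places.

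If $\mu$ and $\nu$ are not orthogonal, some such root $\delta$ is orthogonal to both. The semisimple element $e_{\delta}+e_{-\delta}$ then commutes with $e$. If they are orthogonal, $e$ lies in an $\fsl_2$-triple with neutral element $\mu^{\vee}-\nu^{\vee}$. Its $0$-eigenspace in $\q$ has dimension $12$, and its $2$-eigenspace in $\h$ has dimension $6$. So the reductive centralizer of the triple meets $\q$ nontrivially, and contains a nonzero semisimple element of $\q$. In both cases $e$ is not distinguished.
\end{proof}

Up to $\ul A(\C)$, we may thus take $e^{+}=e_{\beta_1}+e_{\beta_2}$. Its stabilizer in $\ul A^{+}$ is $\mathrm{GSpin}_7\ltimes U$ (see \cite{Igu70}). The first factor acts on $\q^{-}(2)=\C\oplus E$ through $\SO(E)$, where $\dim E=7$, and on $\Delta=\q^{-}(1)$ by the faithful spin representation. The unipotent radical $U\simeq\Delta$ has degree one for $\beta_1^{\vee}+\beta_2^{\vee}$, and $\phi\in U$ acts through Clifford multiplication:
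\[
(s,v,\psi)\longmapsto(s,v,\psi+s\phi+v\cdot\phi),\qquad(s,v,\psi)\in\C\oplus E\oplus\Delta.
\]
Write $e^{-}=(s,v,\psi)$. The invariant polynomials restrict to the algebra generated by $s$ and $(v,v)$, so $s=0$ and $v$ is isotropic. The space $N$ is the normal space to the orbit of $e^{-}$ in $\q^{-}$. There are four cases.

1) \emph{$\psi\in v\cdot\Delta$.} The orbit of $e$ has dimension $16$ or $26$. Using $U$, we may take $\psi=0$. The central torus of $\mathrm{GSpin}_7$ then fixes $e$, and has weights $0$ and $1$ on $N$. The weight $1$ occurs, as $\dim v\cdot\Delta\leq4$. So (N1) holds.

2) \emph{$v=0$, and $\psi\neq0$ is isotropic.} The orbit has dimension $23$, and $N=\C\oplus E\oplus\Delta/\psi^{\perp}$. The stabilizer contains $\gl_3$, under which $E=\C^{3}\oplus\C\oplus(\C^{3})^{*}$. Its center has weight zero on $\det E$ and on $\Sym(\C\oplus E)^{\fsl_3}$, and a nonzero weight on the line $\Delta/\psi^{\perp}$. So (N1) holds.

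3) \emph{$v=0$, and $\psi$ is anisotropic.} The orbit has dimension $24$, the stabilizer is $G_2\ltimes U$, and $N=\C\oplus E$. The stabilizer of a highest weight vector has Levi factor of type $A_4$, which does not contain $G_2$. So $e^{-}$ lies in the open orbit too. The image of the complex orbit of $e$ under $\ul A^{-}$ is therefore among our four cases, and by dimension it is the same orbit.

For $F=\R$, the $A^{+}$-orbits of real points inject into $H^{1}(\R,G_2)$. They are thus told apart by the real form of $G_2$ in the stabilizer, and no automorphism can exchange two of them. For both fields, it follows that some $\alpha\in A^{-}$ fixes $e$.

The element $\alpha$ normalizes the image $G_2$ of the stabilizer in $\GL(N)$. It is trivial on the summand $\C$, because $s$ comes from an invariant. On $E$ it is a scalar multiple of an element of $G_2$, and the scalar is $\pm1$ since $\alpha^{2}\in A^{+}$. The algebra $\Sym(E)^{G_2}$ is generated by a quadratic form. So (N2) holds.

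4) \emph{$v\neq0$ and $\psi\notin v\cdot\Delta$.} The stabilizer of $v$ has Levi factor $\mathrm{GSp}_4$, acting on $\Delta/v\cdot\Delta$ by the standard representation. So we get a single orbit, of dimension $30$, and the stabilizer of $e$ has Levi factor $M\simeq\GL_2$. This is the regular nilpotent orbit. For $F=\C$, (N2) follows at once.

Let $F=\R$. We must show that $A^{-}$ preserves the $A^{+}$-orbit of $e$. Take for $M$ the centralizer of a real $\fsl_2$-triple $(e,h,f)$ with $h\in\h$ and $f\in\q$. The real orbits correspond to the kernel of
\[
H^{1}(\R,M)\longrightarrow H^{1}(\R,\ul A^{+}).
\]
If $M$ is an inner form of $\GL_2$, the source is trivial. Otherwise $M$ is unitary, and the source has three elements, given by the signatures $(2,0)$, $(1,1)$, $(0,2)$. Automorphisms preserve the isomorphism class of the stabilizer. So the orbit can move only if $M=\UU(2)$ and the cocycle $-1\in M$ lies in the kernel. In that case, twisting $\g$ by this cocycle gives a form isomorphic to $\g$. We rule this out.

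The adjoint orbit of $e$ in $\fe_6$ has dimension $60$. Since $e$ is distinguished in $\q$, its reductive centralizer is $\mathrm{Lie}(M)=\gl_2$. By the tables in \cite[Chapter 8]{CM93}, it is the orbit $A_4$. Hence $e$ is principal in the summand $\fsl_5$ of
\[
\fe_6=\fsl_5\oplus\gl_2\oplus Y\oplus Y^{*}\oplus Y'\oplus(Y')^{*},\qquad Y=\Lambda^{2}\C^{5}\otimes\C^{2},\quad Y'=\Lambda^{4}\C^{5}\otimes\det.
\]
Complex conjugation exchanges $Y$ and $Y^{*}$, because the center of $M$ is compact. So the real form of $\fsl_5$ is unitary. It contains a principal nilpotent element, so it is $\mathfrak{su}(3,2)$. The invariant Hermitian form on $\Lambda^{2}\C^{3,2}$ has signature $(4,6)$. Therefore the Killing form has signature $(16,24)$ or $(24,16)$ on the real points of $Y\oplus Y^{*}$.

This space is the $(-1)$-eigenspace of $-1\in M$. Twisting by the cocycle reverses the sign of the Killing form there and leaves it unchanged on the complement. The twisted form has a different signature, so it is not isomorphic to $\g$. Hence (N2) holds.

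Every case gives a contradiction. This proves Theorem \ref{step3} in type (V). \qed

\end{document}
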